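\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\usepackage[margin=2.5cm]{geometry}
\allowdisplaybreaks
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\im}{Im}
\newcommand{\eps}{\varepsilon}
\newcommand{\Y}{\mathcal Y}

\title{When Stochastic Approximation Attains the Bayes Risk:\\ Dense Ising Models at Every Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Composite likelihoods and stochastic gradients make the Ising model estimable, usually at some cost in statistical efficiency. This paper shows that the cost can be removed in the fully connected model with Gaussian couplings, the Sherrington--Kirkpatrick model, when the number of observations is proportional to the number $p$ of variables. The likelihood is replaced by a product of Gaussian components, each centred at an average of neighbouring observations. Stochastic gradient Langevin steps are then applied to this working likelihood. For any prescribed accuracy, after a number of steps that does not depend on $p$, the average of the iterates attains the Bayes risk of the full likelihood and the last iterate is a draw from the exact posterior, in normalized Wasserstein distance. The total cost is $O(p^3)$. The result holds at every temperature and every uniform external field, including the spin glass phase. At zero field, down to and including the critical temperature, the optimal estimator and its risk are found in closed form.
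\end{abstract}

\section{Introduction}

Since Besag (1974) and Lindsay (1988), the usual response to an intractable likelihood has been to multiply tractable pieces of it and accept some loss of efficiency; see Varin et al.\ (2011). The Ising model is the standard example. Alfonzetti et al.\ (2023) lower the computational cost further by maximizing a composite likelihood with averaged stochastic gradients, and they show how the optimization noise adds to the sampling variance. Their theory keeps the dimension fixed, its best case is the accuracy of the composite likelihood estimator, and they leave inference in growing dimension open. This raises a question about the whole approach. In high dimension, can a tractable procedure be as accurate as one based on the full likelihood, and can it report the same uncertainty?

We study the question for the Ising model with $p$ variables and independent Gaussian couplings of variance $\beta^2/p$, observed $n\approx\alpha p$ times. There are about $p^2/2$ parameters, no sparsity and no consistent estimator. Accuracy is therefore a matter of exact constants, as it is for logistic regression in Sur and Cand\`es (2019). The benchmark is the posterior distribution. It is doubly intractable, and the standard samplers for such posteriors need draws from the model itself (Murray et al., 2006). At zero field and $\beta>1$ the model is a spin glass, from which no stable algorithm can sample even approximately (El Alaoui et al., 2022).

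Earlier work on this model falls into two groups. The first gives rigorous polynomial bounds on the sample size: Anari et al.\ (2023) treat $\beta<1/4$; Gaitonde and Mossel (2023) cover the high-temperature phase; Chandrasekaran and Klivans (2024) reach low temperatures. These bounds do not identify the optimal error. The second group comes from statistical physics and is not rigorous. Berg (2017) and Bachschmid-Romano and Opper (2017) use the replica method to optimize over estimators that fit one node at a time. Nguyen and Berg (2012) and Decelle and Ricci-Tersenghi (2016) propose clustering low-temperature data and applying mean-field formulas within clusters, an idea on which our method builds. To our knowledge, no tractable estimator has been shown to be optimal among all estimators in this regime, at any temperature.

We make two contributions. First, Section~\ref{sec:method} introduces an algorithm that never simulates the model, and Theorem~\ref{th:main} in Section~\ref{sec:theory} shows that it recovers the posterior mean and the posterior distribution, for all $\alpha$, $\beta$ and uniform fields. There is thus no gap between computational and statistical optimality, even in the spin glass phase. Second, for zero field and $\beta\le1$, Theorem~\ref{th:closed} identifies the posterior mean with an explicit function of the sample covariance matrix and gives the limiting Bayes risk. Section~\ref{sec:disc} discusses limitations, and the appendices contain the proofs.

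\section{Working Likelihood, Stochastic Approximation}\label{sec:method}

\subsection{The Model and Its Posterior}

For a symmetric $p\times p$ matrix $A$ and a field $h\ge0$, let
\begin{equation}\label{eq:model}
P_A(y)=\frac1{Z(A)}\exp\Big\{\frac12y^\top Ay+h\sum_{j=1}^py_j\Big\},\qquad y\in\{-1,1\}^p,
\end{equation}
and $\Sigma(A)=\sum_yyy^\top P_A(y)$. Write $\mathrm{GOE}(\beta)$ for the law of a symmetric matrix with independent $\mathcal N(0,\beta^2/p)$ entries above the diagonal and $\mathcal N(0,2\beta^2/p)$ entries on it. The true parameter is $\Theta\sim\mathrm{GOE}(\beta)$, and the data $\Y=(Y_1,\dots,Y_n)$ are independent draws from $P_\Theta$. The diagonal does not affect \eqref{eq:model}. It is kept for convenience and contributes only $O(1/p)$ to the risk below.

We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_F$ and $\langle\cdot,\cdot\rangle$ for the Frobenius norm and inner product, and $\|\cdot\|_*$ for the nuclear norm. Scalar functions act on symmetric matrices through their eigenvalues, and on vectors coordinatewise.

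Let $\pi$ be the posterior law of $\Theta$ and $\hat\Theta=E(\Theta\mid\Y)$. The Bayes risk
\[
\mathcal R_p=p^{-1}E\|\hat\Theta-\Theta\|_F^2
\]
is the smallest risk of any estimator, whatever its running time. Put $S=n^{-1}\sum_iY_iY_i^\top$ and $\rho=\beta^2n/p$. The rescaled posterior score is
\begin{equation}\label{eq:score}
b(A)=\frac{2\beta^2}p\nabla\log\pi(A)=-A+\rho\{S-\Sigma(A)\}.
\end{equation}
The posterior is strongly log-concave. The obstacle is $\Sigma(A)$, which is a sum of $2^p$ terms.

\subsection{Proposed Method}

At low temperature $P_\Theta$ is a mixture of states with different means. We estimate the mean of the state containing each observation, and then model the residual.

\begin{definition}\label{def:local}
Fix integers $k\le N$ and $\tau\in(0,1)$, and let $\phi(x)=1/\max(x,\tau)$. For $y\in\{-1,1\}^p$, let $\hat m(y)$ be the average of the $k$ vectors among $Y_1,\dots,Y_N$ that have the largest inner products with $y$, with ties broken by index. Set
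\[
r(y)=y-\hat m(y),\qquad \hat D(y)=\diag\{\phi(1-\hat m_j(y)^2)\}+\beta^2\{1-\|\hat m(y)\|^2/p\}I,
\]
and write $r_i=r(Y_i)$ and $\hat D_i=\hat D(Y_i)$.
\end{definition}

The working model treats $r_i$ as Gaussian with precision matrix $\hat D_i-A$. This gives the log-likelihood components
\[
\ell_i(A)=\tfrac12\log\det(\hat D_i-A)-\tfrac12r_i^\top(\hat D_i-A)r_i,\qquad 2\nabla\ell_i(A)=r_ir_i^\top-(\hat D_i-A)^{-1}.
\]
Their sum approximates a conditional composite likelihood, in which each observation is conditioned on its state. To keep the gradients bounded, we replace the inverse by $\phi$. We also replace $S_r=n^{-1}\sum_ir_ir_i^\top$ by $\hat S=\min(S_r,2/\tau)$, which caps its eigenvalues. The stochastic gradients and their average are
\[
\tilde b_i(A)=-A+\rho\{\hat S-\phi(\hat D_i-A)\},\qquad \tilde b(A)=\frac1n\sum_{i=1}^n\tilde b_i(A).
\]
Let $\Pi$ clip the eigenvalues of a symmetric matrix to $[-3\beta,3\beta]$. Algorithm~\ref{algo} combines the Langevin update of Welling and Teh (2011) with the averaging of Polyak and Juditsky (1992).

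\begin{algorithm}[h]
\caption{Averaged Langevin approximation with local means}\label{algo}
\begin{algorithmic}[1]
\State \textbf{Input:} $\Y$, $\beta$, $\tau$, $k$, $N$, stepsize $\eta$, number of iterations $T$.
\State \textbf{Centring Step:} Compute $\hat D_1,\dots,\hat D_n$ and $\hat S$, and set $\Theta_0=0$.
\For{$t=1,\dots,T$}
\State \textbf{Sampling Step:} Draw $I_t$ uniformly from $\{1,\dots,n\}$ and $G_t\sim\mathrm{GOE}(\beta)$, independently.
\State \textbf{Update Step:} $\Theta_t=\Pi\{\Theta_{t-1}+\eta\,\tilde b_{I_t}(\Theta_{t-1})+\sqrt{2\eta}\,G_t\}$.
\EndFor
\State \textbf{Output:} The estimate $\bar\Theta=T^{-1}\sum_{t=1}^T\Theta_t$ and the draw $\Theta_T$.
\end{algorithmic}
\end{algorithm}

\subsection{Implementation Remarks}

The local means cost $O(nNp)$ operations and $S_r$ costs $O(np^2)$. The rest consists of $2T+1$ symmetric eigendecompositions, each counted as $O(p^3)$. None of the tuning constants will depend on $p$. For $n\asymp p$ the total is therefore $O(p^3)$, the same order as forming and inverting one sample covariance matrix. The algorithm does not use $h$, although it will be compared with a posterior that knows $h$.

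\section{Theoretical Results}\label{sec:theory}

Proposition~\ref{prop:score} compares the working score with the exact one. Theorem~\ref{th:main} and Corollary~\ref{cor} turn this into optimality of the algorithm, and Theorem~\ref{th:closed} gives the closed form.

\begin{assumption}\label{ass:model}
The constants $\beta>0$ and $h\ge0$ are fixed, $\Theta\sim\mathrm{GOE}(\beta)$, and $Y_1,\dots,Y_n$ are independent with law $P_\Theta$ given $\Theta$.
\end{assumption}
\begin{assumption}\label{ass:n}
As $p\to\infty$, $n/p\to\alpha\in(0,\infty)$.
\end{assumption}

No mixing, sparsity or high-temperature condition is imposed, and $\alpha<1$ is allowed. All limits are taken as $p\to\infty$ with the tuning constants fixed. Constants denoted by $C$ depend only on $(\alpha,\beta,h)$, and those denoted by $C_\tau$ may also depend on $\tau$. Define the score error by $\Delta(A)=\{b(A)-\tilde b(A)\}/\rho$.

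\begin{proposition}\label{prop:score}
Under Assumptions~\ref{ass:model}--\ref{ass:n}, for every $\tau\in(0,1)$ there are integers $k\le N$ such that
\[
\limsup p^{-1}E\|\Delta(\Theta)\|_*\le C\tau^{1/3}.
\]
If $h=0$ and $\beta\le1$, the bound also holds with $\hat m\equiv0$.
\end{proposition}

The proposition concerns the score at the true parameter only. This is enough, because a posterior draw has the same joint law with the data as the true parameter. The working score is thus accurate along the stationary Langevin diffusion of the exact posterior, and its monotonicity pulls the algorithm towards that diffusion. Let $W_2$ be the quadratic Wasserstein distance, taken in Frobenius norm for matrices.

\begin{theorem}\label{th:main}
Let Assumptions~\ref{ass:model}--\ref{ass:n} hold. Fix $\tau\in(0,1)$ and choose $\hat m$ as in Proposition~\ref{prop:score}. For all $\eta\in(0,1/2]$ and $T\ge1$,
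\begin{align}
\limsup\frac1pE\,W_2^2\{\mathrm{Law}(\Theta_T\mid\Y),\pi\}&\le C\tau^{1/3}+C_\tau\eta^{1/2}+\beta^2e^{-2\eta T},\label{eq:w2}\\
\limsup\frac1pE\|\bar\Theta-\hat\Theta\|_F^2&\le C\tau^{1/3}+C_\tau\eta^{1/2}+\frac C{\eta T}.\label{eq:mean}
\end{align}
\end{theorem}

The three terms come from the working likelihood, the stepsize and the finite run. They are made arbitrarily small by choosing $\tau$, $\eta$ and $T$ in that order.

\begin{corollary}\label{cor}
For every $\eps>0$ there are $\tau,k,N,\eta,T$, not depending on $p$, such that the following hold for all large $p$.
\begin{itemize}
\item[(i)] The estimate is efficient: $p^{-1}E\|\bar\Theta-\Theta\|_F^2\le(1+\eps)\mathcal R_p$.
\item[(ii)] Each edge receives its posterior law: for $j\ne j'$, the expected squared $W_2$ distance between the conditional laws of $\sqrt p\,(\Theta_T)_{jj'}$ and $\sqrt p\,\Theta_{jj'}$ given $\Y$ is at most $\eps$.
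\item[(iii)] The run estimates its own error: $p^{-1}E(\|\Theta_T-\bar\Theta\|_F-\|\Theta-\bar\Theta\|_F)^2\le\eps$.
\end{itemize}
\end{corollary}

When $h=0$ and $\beta\le1$, no iteration is needed for point estimation. Let $\kappa(x)=(1-x)(1-\beta^2x)/x$ and consider the equation
\begin{equation}\label{eq:cubic}
z=\frac1{\alpha\beta^2x}-\frac1{\kappa(x)}.
\end{equation}
Its right side decreases from $+\infty$ to $-\infty$ on $(0,1)$. For $z=\lambda\ge0$, let $x_0(\lambda)$ be the root in that interval, and set
\[
\xi(\lambda)=\alpha\beta^2\lambda-\kappa\{x_0(\lambda)\}.
\]

\begin{theorem}\label{th:closed}
Let Assumptions~\ref{ass:model}--\ref{ass:n} hold with $h=0$ and $\beta\le1$. The spectral distribution of $S$ converges weakly in probability to the law $\mu$ determined by
\[
\int\frac{\mu(d\lambda)}{\lambda-z}=\alpha\kappa(x)+\frac{\alpha-1}z,\qquad z<0,
\]
where $x$ is the unique root of \eqref{eq:cubic} in $(\beta^{-2},\infty)$. Moreover,
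\[
p^{-1}E\|\xi(S)-\hat\Theta\|_F^2\to0,\qquad \mathcal R_p\to\beta^2-\int\xi^2\,d\mu.
\]
\end{theorem}

As $\alpha\to\infty$, $\xi(\lambda)\to1+\beta^2-1/\lambda$, which is the mean-field rule of inverting the sample covariance. For finite $\alpha$, $\xi$ is a shrinkage rule of the kind found by Ledoit and P\'ech\'e (2011). For Gaussian data and a rotation-invariant prior, symmetry forces the Bayes estimator to share its eigenvectors with $S$ (Bun et al., 2017). The Ising likelihood has no such symmetry, and Theorem~\ref{th:main} supplies the missing step.

\section{Discussion}\label{sec:disc}

In the dense Ising model with $n\asymp p$, avoiding the likelihood need not cost any accuracy to leading order. The data reveal the states of the model, which are the hard part to find by simulation. Within a state, a Gaussian working likelihood carries all of the leading-order information about the couplings.

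The results have limits. Optimality is with respect to the Gaussian law of the couplings, with $\beta$ known and one field common to all variables. We give no rate in $p$, no explicit values of $k$ and $N$, and no numerical study. The error is measured in normalized Frobenius norm, which does not control a few exceptional directions. Outside the range of Theorem~\ref{th:closed}, the Bayes risk is attained but no formula for it is obtained. In that range the proof also uses results from three recent preprints, quoted as (F3) and (F4) below. All results on spin glasses enter through Lemma~\ref{lem:overlap}, which is the natural place to start an extension to unequal fields.

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}
Alfonzetti, G., Bellio, R., Chen, Y. and Moustaki, I. (2023). When composite likelihood meets stochastic approximation. arXiv:2310.04165.

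Anari, N., Jain, V., Koehler, F., Pham, H. T. and Vuong, T.-D. (2023). Universality of spectral independence with applications to fast mixing in spin glasses. arXiv:2307.10466.

Aronow, P. M. and Lopatto, P. (2026). Overlap structure of mixed even $p$-spin models. arXiv:2609.17442.

Auffinger, A. and Jagannath, A. (2019). Thouless--Anderson--Palmer equations for generic $p$-spin glasses. \emph{Ann. Probab.} 47.

Bachschmid-Romano, L. and Opper, M. (2017). A statistical physics approach to learning curves for the inverse Ising problem. arXiv:1705.05403.

Bai, Z. and Zhou, W. (2008). Large sample covariance matrices without independence structures in columns. \emph{Statist. Sinica} 18.

Berg, J. (2017). Statistical mechanics of the inverse Ising problem and the optimal objective function. arXiv:1611.04281.

Besag, J. (1974). Spatial interaction and the statistical analysis of lattice systems. \emph{J. R. Stat. Soc. B} 36.

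Biane, P. (1997). On the free convolution with a semi-circular distribution. \emph{Indiana Univ. Math. J.} 46.

Bun, J., Bouchaud, J.-P. and Potters, M. (2017). Cleaning large correlation matrices: tools from random matrix theory. \emph{Phys. Rep.} 666.

Chandrasekaran, G. and Klivans, A. (2024). Learning the Sherrington--Kirkpatrick model even at low temperature. arXiv:2411.11174.

Chen, W.-K. (2017). Variational representations for the Parisi functional and the two-dimensional Guerra--Talagrand bound. \emph{Ann. Probab.} 45.

Dalalyan, A. S. and Karagulyan, A. (2019). User-friendly guarantees for the Langevin Monte Carlo with inaccurate gradient. \emph{Stochastic Process. Appl.} 129.

Decelle, A. and Ricci-Tersenghi, F. (2016). Solving the inverse Ising problem by mean-field methods in a clustered phase space with many states. arXiv:1501.03034.

Du, H., Huang, B., Mohanty, S. and Rajaraman, A. (2026). Sampling from the Sherrington--Kirkpatrick model up to criticality. arXiv:2610.17717.

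El Alaoui, A. and Gaitonde, J. (2022). Bounds on the covariance matrix of the Sherrington--Kirkpatrick model. arXiv:2212.02445.

El Alaoui, A. and Montanari, A. (2022). An information-theoretic view of stochastic localization. \emph{IEEE Trans. Inform. Theory} 68.

El Alaoui, A., Montanari, A. and Sellke, M. (2022). Sampling from the Sherrington--Kirkpatrick Gibbs measure via algorithmic stochastic localization. arXiv:2203.05093.

Eldan, R. (2020). Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. \emph{Probab. Theory Related Fields} 176.

Gaitonde, J. and Mossel, E. (2023). A unified approach to learning Ising models: beyond independence and bounded width. arXiv:2311.09197.

Ledoit, O. and P\'ech\'e, S. (2011). Eigenvectors of some large sample covariance matrix ensembles. \emph{Probab. Theory Related Fields} 151.

Lindsay, B. G. (1988). Composite likelihood methods. \emph{Contemp. Math.} 80.

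Lopatto, P. (2026a). Full replica symmetry breaking in the Sherrington--Kirkpatrick model. arXiv:2607.11756.

Lopatto, P. (2026b). Parisi measure of the Sherrington--Kirkpatrick model with external field. arXiv:2610.00127.

Murray, I., Ghahramani, Z. and MacKay, D. J. C. (2006). MCMC for doubly-intractable distributions. \emph{Proc. UAI}.

Nguyen, H. C. and Berg, J. (2012). Mean-field theory for the inverse Ising problem at low temperatures. \emph{Phys. Rev. Lett.} 109.

Nickl, R. and Wang, S. (2020). On polynomial-time computation of high-dimensional posterior measures by Langevin-type algorithms. arXiv:2009.05298.

Pastur, L. A. (1972). On the spectrum of random matrices. \emph{Theoret. Math. Phys.} 10.

Plefka, T. (1982). Convergence condition of the TAP equation for the infinite-ranged Ising spin glass model. \emph{J. Phys. A} 15.

Polyak, B. T. and Juditsky, A. B. (1992). Acceleration of stochastic approximation by averaging. \emph{SIAM J. Control Optim.} 30.

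Sur, P. and Cand\`es, E. J. (2019). A modern maximum-likelihood theory for high-dimensional logistic regression. \emph{Proc. Natl. Acad. Sci.} 116.

Talagrand, M. (2006). The Parisi formula. \emph{Ann. of Math.} 163.

Talagrand, M. (2011). \emph{Mean Field Models for Spin Glasses}, Volumes I and II. Springer.

Thouless, D. J., Anderson, P. W. and Palmer, R. G. (1977). Solution of `Solvable model of a spin glass'. \emph{Philos. Mag.} 35.

Varin, C., Reid, N. and Firth, D. (2011). An overview of composite likelihood methods. \emph{Statist. Sinica} 21.

Welling, M. and Teh, Y. W. (2011). Bayesian learning via stochastic gradient Langevin dynamics. \emph{Proc. ICML}.
\par}

\appendix
\section{Accuracy of the Working Score}

We use the standard facts that $\|\Theta\|\to2\beta$ in probability and that $E(\|\Theta\|-3\beta)_+^2$ is exponentially small in $p$. If $A$ and $A'$ are symmetric with eigenpairs $(\lambda_j,v_j)$ and $(\lambda'_l,v'_l)$, then
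\[
v_j^\top\{f(A)-f(A')\}v'_l=\{f(\lambda_j)-f(\lambda'_l)\}\,v_j^\top v'_l .
\]
Hence $A\mapsto f(A)$ has the same Lipschitz constant as $f$ in Frobenius norm, and $\langle f(A)-f(A'),A-A'\rangle\le0$ when $f$ is nonincreasing. The function $\phi$ is nonincreasing and $\tau^{-2}$-Lipschitz.

The proof of Proposition~\ref{prop:score} uses five lemmas. Lemmas~\ref{lem:overlap} and~\ref{lem:local} show that $\hat m(Y)$ is close to the conditional mean of $Y$ given a very noisy copy of it. Lemmas~\ref{lem:tap}--\ref{lem:cov} identify the corresponding conditional covariance.

\subsection{Overlaps}

Let $R(y,y')=y^\top y'/p$. Let $\zeta(\cdot)$ be the distribution function of the Parisi measure for $(\beta,h)$, and let $q_*$ be the largest point of its support. Define $\Phi$, $U$ and $\Gamma$ by
\begin{gather}
\Phi_s+\tfrac12\beta^2\{\Phi_{xx}+\zeta(s)\Phi_x^2\}=0,\qquad\Phi(1,x)=\log(2\cosh x),\label{eq:pde}\\
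dU_s=\beta^2\zeta(s)\Phi_x(s,U_s)\,ds+\beta\,dB_s,\quad U_0=h,\qquad\Gamma(s)=E\Phi_x(s,U_s)^2,\notag
\end{gather}
where $B$ is a Brownian motion. For $s\ge q_*$ we have $\Gamma(s)=E\tanh^2U_s$ and $\Gamma'(s)=\beta^2E\sech^4U_s$, and $\Gamma$ is smooth on $(q_*,1)$. We quote four results.

\begin{itemize}
\item[(F1)] The limit $\mathcal P=\lim p^{-1}E\log Z(\Theta)$ equals $\Phi(0,h)-\frac12\beta^2\int_0^1s\zeta(s)\,ds$, and $q_*=0$ if $h=0$ and $\beta\le1$ (Talagrand, 2006, 2011). Also, $\Gamma(q_*)=q_*<1$ and $\Gamma'(q_*)\le1$ (Chen, 2017, Proposition 1).

\item[(F2)] Let $Z_2(u)=Z(\Theta)^2P_\Theta^{\otimes2}(R=u)$ for an attainable value $u\ge q_*$. For every real $\lambda$,
\[
p^{-1}E\log Z_2(u)\le2\mathcal P+2\{\Psi(0,h)-\Phi(0,h)\}-\lambda u,
\]
where $\Psi$ solves the equation in \eqref{eq:pde} on $[0,u]$ with $\Psi(u,x)=\Phi(u,x)+\frac12\log(\cosh\lambda+\tanh^2x\,\sinh\lambda)$. This is the two-dimensional Guerra--Talagrand bound (Talagrand, 2011, Section 15.7; Chen, 2017), with trial distribution function $\zeta(s)/2$ for $s<u$ and $1$ for $s\ge u$.

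\item[(F3)] Suppose $q_*>0$ and $s\in(q_*,1)$. If $\Gamma(s)\le s\Gamma'(s)$ and $\Gamma''(s)=0$, then $\Gamma'''(s)>0$. For $h>0$ this is Theorem 2.3 with Lemma 2.1 of Lopatto (2026b). For $h=0$ it is the crossing property of Lopatto (2026a), which does not need the first condition.

\item[(F4)] Let $Y_1,Y_2,\dots$ be independent draws from $P_\Theta$. Set $\bar R_{il}=R(Y_i,Y_l)$ if $h>0$ and $\bar R_{il}=|R(Y_i,Y_l)|$ if $h=0$. This array converges in law. In the limit, $\bar R_{12}$ has law $d\zeta$, and the law of $\bar R_{1,l+1}$ given the first $l\times l$ block is $l^{-1}(d\zeta+\sum_{i=2}^l\delta_{\bar R_{1i}})$ (Aronow and Lopatto, 2026, Theorems 1.1 and 1.2).
\end{itemize}

From now on, $Y$ is a further draw from $P_\Theta$, independent of the data given $\Theta$.

\begin{lemma}\label{lem:overlap}
Let $\eps>0$.

(a) There is $c>0$ such that $P\{R(Y_1,Y_2)>q_*+\eps\}\le e^{-cp}$ for all large $p$.

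(b) For every $k$, $\lim_{N\to\infty}\limsup_pP[\#\{l\le N:R(Y,Y_l)>q_*-\eps\}<k]=0$.
\end{lemma}

\noindent\textit{Proof of Lemma~\ref{lem:overlap}:} We first show that $\Gamma(u)<u$ on $(q_*,1]$. If $q_*=0$, then (F1) gives $h=0$ and $\beta^2=\Gamma'(0)\le1$, and the claim follows from $\Gamma'(s)<\beta^2$ for $s>0$.

If $q_*>0$, we follow the argument by which Lopatto (2026b) excludes gaps in the support. Put $L(s)=\Gamma(s)-s\Gamma'(s)$, so that $(\Gamma/s)'=-L/s^2$ and $L(q_*)\ge0$. Suppose that $\Gamma(u)\ge u$ for some $u>q_*$. Since $\Gamma(q_*)=q_*$ and $\Gamma(1)<1$, there are points $q_*<s_1<u<s_2<1$ with $L(s_1)\le0<L(s_2)$. The minimum of $L$ over $[q_*,s_2]$ is therefore attained at an interior point, where $L\le0$. At that point $L'=-s\Gamma''=0$ and $L''=-s\Gamma'''\ge0$, which contradicts (F3).

Next let $v=\Psi-\Phi$ in (F2). By \eqref{eq:pde} and It\^o's formula, the bounded process $e^{2v(s,U_s)}$ has drift $\beta^2\{2-\zeta(s)\}v_x^2e^{2v}\ge0$. Together with Hoeffding's lemma, this gives
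\[
2v(0,h)\le\log\{\cosh\lambda+\Gamma(u)\sinh\lambda\}\le\lambda\Gamma(u)+\lambda^2/2 .
\]
Taking $\lambda=u-\Gamma(u)$, we obtain $p^{-1}E\log Z_2(u)\le2\mathcal P-\{u-\Gamma(u)\}^2/2$. The last term is bounded away from zero for $u\ge q_*+\eps$. Both $p^{-1}\log Z$ and $p^{-1}\log Z_2(u)$ are $O(p^{-1/2})$-Lipschitz functions of independent standard Gaussians. Gaussian concentration, (F1) and a union bound over at most $p+1$ values of $u$ prove (a).

For (b), let $c_0>0$ be the Parisi mass of $(q_*-\eps,1]$. By (F4), the limiting probability of the closed event $\{\bar R_{1l}\le q_*-\eps,\ 2\le l\le N+1\}$ is $\prod_{l=1}^N(1-c_0/l)$, which tends to zero with $N$. Splitting the draws into $k$ blocks proves (b) for $\bar R$, for every $k$. When $h=0$, multiplying the $Y_l$ by independent fair signs preserves the joint law, so (b) follows for $R$ as well. \qed

\subsection{Local means}

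Let $X_s=sY+B_s$, where $B$ is now an independent Brownian motion in $\mathbb R^p$. Given $\Theta$ and the path of $X$ up to time $s$, the law of $Y$ is proportional to $e^{y^\top X_s}P_\Theta(y)$. Denote its expectation operator by $E_s$, its mean by $m=m_s$ and its covariance by $V=V_s$. This is stochastic localization (Eldan, 2020; El Alaoui and Montanari, 2022). The process $\tilde B_s=X_s-\int_0^sm_u\,du$ is a Brownian motion and $dm_s=V_s\,d\tilde B_s$. Since $\|m_1\|^2\le p$, It\^o's isometry gives
\begin{equation}\label{eq:pin}
\int_0^1E(\|V_s\|_F^2\mid\Theta)\,ds\le p.
\end{equation}
The same bound holds for any law on a cube of dimension at most $p$. Below, $s$ is drawn uniformly from an interval, independently of everything else.

\begin{lemma}\label{lem:local}
For every $\eps_0>0$ there are $\delta\in(0,1)$ and $k\le N$ such that, for $s$ uniform on $(0,\delta)$,
\[
\limsup p^{-1}E\|\hat m(Y)-m\|^2\le\eps_0 .
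\]
If $q_*=0$, this also holds with $\hat m\equiv0$.
\end{lemma}

\noindent\textit{Proof of Lemma~\ref{lem:local}:} The vector $\hat m=\hat m(Y)$ is a convex combination of $Y_1,\dots,Y_N$. By \eqref{eq:pin},
\[
E\{Y_l^\top(Y-m)\}^2=EY_l^\top VY_l\le pE\|V\|_F\le p^{3/2}\delta^{-1/2}.
\]
Hence $E|\hat m^\top(Y-m)|=o(p)$. Since $Em^\top(Y-m)=0$,
\begin{equation}\label{eq:pyth}
E\|\hat m-m\|^2=E\|Y-\hat m\|^2-E\|Y-m\|^2+o(p).
\end{equation}

Fix $\eps>0$ and $k\ge1/\eps$. Suppose that $k$ of the vectors $Y_1,\dots,Y_N$ have overlap above $q_*-\eps$ with $Y$, and that all overlaps among these $N$ vectors are at most $q_*+\eps$. Expanding the square then gives
\[
p^{-1}\|Y-\hat m\|^2\le1-2(q_*-\eps)+(q_*+\eps)+1/k\le1-q_*+4\eps .
\]
The left side never exceeds $4$. By Lemma~\ref{lem:overlap}, for $N$ large enough its expectation has upper limit at most $1-q_*+5\eps$. If $q_*=0$, this bound is immediate for $\hat m\equiv0$.

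For the other term in \eqref{eq:pyth}, let $Y'$ be a conditionally independent copy of $Y$ given $(\Theta,s,X_s)$. Then $p^{-1}E\|Y-m\|^2=1-ER(Y,Y')$. For fixed $s$, the Kullback--Leibler divergence of the law of $(\Theta,Y,Y')$ from that of $(\Theta,Y_1,Y_2)$ is the mutual information
\[
I(Y;Y'\mid\Theta)\le I(Y;X_s\mid\Theta)\le ps/2 .
\]
For any event $\mathcal A$ and laws $P,Q$ we have $P(\mathcal A)\log\{1/Q(\mathcal A)\}\le\mathrm{KL}(P\|Q)+\log2$. Lemma~\ref{lem:overlap}(a) therefore gives $P\{R(Y,Y')>q_*+\eps\}\le\delta/(2c)+o(1)$. For $\delta\le2c\eps$ we get $p^{-1}E\|Y-m\|^2\ge1-q_*-2\eps-o(1)$. Take $\eps=\eps_0/7$ in \eqref{eq:pyth}. \qed

\subsection{Local covariances}

In this subsection $s$ is uniform on $(0,1)$. Statements about convergence in probability then also hold for $s$ uniform on $(0,\delta)$, for fixed $\delta$. The coordinates are exchangeable, so the index $j$ is arbitrary. Put
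\begin{gather*}
q=\|m\|^2/p,\qquad a_j=(1-m_j^2)^{-1},\qquad D=\diag(a_j)+\beta^2(1-q)I,\\
u=h\mathbf 1+X_s+\Theta m-\beta^2(1-q)m,\qquad e=m-\tanh u.
\end{gather*}
The relation $e\approx0$ is the equation of Thouless et al.\ (1977). We derive it by the cavity method, as in Talagrand (2011) and Auffinger and Jagannath (2019). The relation $V\approx(D-\Theta)^{-1}$ goes back to Plefka (1982). Sharper forms of it are known at high temperature (El Alaoui and Gaitonde, 2022; Du et al., 2026). We need only an averaged form, but at every temperature.

\begin{lemma}\label{lem:tap}
We have $e_j=o_P(1)$. Every moment of $a_j$ is bounded, uniformly in $p$ and conditionally on $s\le1$.
\end{lemma}

\noindent\textit{Proof of Lemma~\ref{lem:tap}:} Let $\sigma=Y_{-j}$ and $g=(\Theta_{jl})_{l\ne j}$. Let $\nu$ be the Ising law with couplings $\Theta_{-j,-j}$ and field $h$. Summing over $Y_j$ gives
\[
P(\sigma\mid\Theta)=\frac{\nu(\sigma)\cosh(h+g^\top\sigma)}{\sum_{\sigma'}\nu(\sigma')\cosh(h+g^\top\sigma')}\le\nu(\sigma)\cosh(h+g^\top\sigma).
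\]
Let $Q$ be the law of $(\Theta,\sigma,s,X_{s,-j})$ when $\sigma$ is drawn from $\nu$ instead. Under $Q$, the Gaussian vector $g$ is independent of $(\Theta_{-j,-j},\sigma,s,X_{s,-j})$. The true law has density at most $\cosh(h+g^\top\sigma)$ with respect to $Q$, and this is bounded in $L^2(Q)$. Thus tightness and convergence in probability pass from $Q$ to $P$, and $g^\top\sigma$ has bounded exponential moments under $P$.

Conditioning on $\sigma$ shows that $1-m_j^2\ge E_s\sech^2(h+X_{s,j}+g^\top\sigma)$. By Jensen's inequality, $Ea_j^l\le E\cosh^{2l}(h+X_{s,j}+g^\top\sigma)$, which proves the moment bound.

Let $\nu_s(\sigma)\propto\nu(\sigma)\exp(\sigma^\top X_{s,-j})$, with mean $\tilde m$ and covariance $\tilde V$. Set $w(\sigma)=g^\top(\sigma-\tilde m)$ and $v=\beta^2\tr\tilde V/p$. By \eqref{eq:pin}, $E_Q\|\tilde V\|_F^2\le p$.

Draw $\sigma^1,\sigma^2$ independently from $\nu_s$. As a function of $g$, the pair $(w(\sigma^1),w(\sigma^2))$ is centred Gaussian under $Q$, with covariance entries bounded by $4\beta^2$. Under $\nu_s^{\otimes2}$, the off-diagonal entry has second moment $\beta^4\|\tilde V\|_F^2/p^2$. The diagonal entries have mean $v$ and variance $4\beta^4\tilde m^\top\tilde V\tilde m/p^2\le4\beta^4\|\tilde V\|_F/p$. The covariance matrix is therefore $vI_2+o_Q(1)$. Expanding the mean square, we find that for every continuous $f$ of at most exponential growth,
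\[
\nu_s\{f(w)\}=\int f\,d\mathcal N(0,v)+o_P(1).
\]

Let $z=h+X_{s,j}+g^\top\tilde m$, which is tight. Under $E_s$, the law of $(Y_j,\sigma)$ is proportional to $\nu_s(\sigma)e^{y_j\{z+w(\sigma)\}}$. Using $f(w)=e^{\pm w}$ and $f(w)=we^{\pm w}$, we obtain
\[
m_j=\frac{\nu_s\sinh(z+w)}{\nu_s\cosh(z+w)}=\tanh z+o_P(1),\qquad
g^\top(m_{-j}-\tilde m)=\frac{\nu_s\{w\cosh(z+w)\}}{\nu_s\cosh(z+w)}=v\tanh z+o_P(1).
\]
By Cauchy--Schwarz, $\|m_{-j}-\tilde m\|^2\le\|\tilde V\|\,\nu_s\cosh^2(z+w)=o_P(p)$. Since $\tr\tilde V=p-1-\|\tilde m\|^2$, it follows that $v=\beta^2(1-q)+o_P(1)$. Finally $\Theta_{jj}=o_P(1)$, so $u_j=z+o_P(1)$ and $e_j=o_P(1)$. \qed

\begin{lemma}\label{lem:dtap}
We have $\|(D-\Theta)V-I\|_*=o_P(p)$.
\end{lemma}

\noindent\textit{Proof of Lemma~\ref{lem:dtap}:} The idea is that a semimartingale which is small at most times, and whose drift is integrable, has a small diffusion coefficient at most times. It\^o's formula gives $du=M\,d\tilde B+\gamma\,ds$, where
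\[
M=I+\{\Theta-\beta^2(1-q)I\}V+\frac{2\beta^2}pmm^\top V,\qquad
\gamma=m+\frac{\beta^2}p\|V\|_F^2\,m+\frac{2\beta^2}pV^2m.
\]
We have $\|M\|_F\le\sqrt p+(\|\Theta\|+3\beta^2)\|V\|_F$ and $\sum_j|\gamma_j|\le p+3\beta^2\|V\|_F^2$. Write $M_j$ and $V_j$ for the $j$th rows. By \eqref{eq:pin} and exchangeability,
\begin{equation}\label{eq:rows}
E\{\|V_j\|^2+\|M_j\|^2+|\gamma_j|\}\le C.
\end{equation}

The process $e_j$ is bounded by $2$. Its diffusion coefficient is $\omega_j=V_j-\sech^2(u_j)M_j$, and its drift is at most $|\gamma_j|+\|M_j\|^2$ in absolute value. Apply It\^o's formula on $[0,1]$ to $f(e_j)$, with $f(x)=(x^2+\eps^2)^{1/2}$. We have $|f'|\le1$ and $f''\ge(3\eps)^{-1}\mathbf 1\{|x|\le\eps\}$, so \eqref{eq:rows} gives
\[
E[\|\omega_j\|^2\mathbf 1\{|e_j|\le\eps\}]\le C\eps .
\]
Since $\eps$ is arbitrary and $e_j=o_P(1)$, we conclude that $\|\omega_j\|=o_P(1)$.

Now
\[
a_jV_j-M_j=a_j\omega_j+(a_j\sech^2u_j-1)M_j,\qquad|a_j\sech^2u_j-1|\le2a_j|e_j|,
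\]
so $\|a_jV_j-M_j\|=o_P(1)$. This norm is bounded in $L^{3/2}$ by H\"older's inequality, Lemma~\ref{lem:tap} and \eqref{eq:rows}. It therefore tends to zero in $L^1$. The nuclear norm is at most the sum of the row norms, so $E\|\diag(a_j)V-M\|_*=o(p)$. Finally,
\[
(D-\Theta)V-I=\diag(a_j)V-M+2\beta^2mm^\top V/p,
\]
and the last term has nuclear norm at most $2\beta^2\|V\|_F=O_P(\sqrt p)$. \qed

\medskip
The matrix $D-\Theta$ may have eigenvalues arbitrarily close to zero, so it cannot simply be inverted. The next lemma deals with this, with a constant that does not depend on $\delta$.

\begin{lemma}\label{lem:cov}
For all $\tau,\delta\in(0,1)$ and $s$ uniform on $(0,\delta)$,
\[
\limsup p^{-1}E\|V-\phi(D-\Theta)\|_*\le C\tau^{1/3}.
\]
\end{lemma}

\noindent\textit{Proof of Lemma~\ref{lem:cov}:} Let $A=D-\Theta$ and $\mathcal E=AV-I$. Let $F$ be the spectral distribution function of $A$, and $P_x$ the projection onto its eigenvalues that are at most $x$. Since $V\succeq0$, we have $\tr(P_0\mathcal E)\le-\tr P_0$. Lemma~\ref{lem:dtap} gives $F(0)=o_P(1)$. We claim that, for each $x\in(0,1]$,
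\begin{equation}\label{eq:edge}
F(x)\le Cx^{4/3}+o_P(1).
\end{equation}

First let $D'$ be a deterministic diagonal matrix with entries in $[-K,K]$, whose spectral distribution converges to $H$. By Pastur (1972), for $\im z>0$ the transform $g_p(z;D')=p^{-1}\tr(D'-\Theta-z)^{-1}$ converges in probability to the solution, with positive imaginary part, of
\[
g=\int\frac{H(d\lambda)}{\lambda-w},\qquad w=z+\beta^2g .
\]
We use a regularity estimate of the type proved by Biane (1997). Let $J=\beta^2\int(\lambda-w)^{-2}dH$, so that $\beta^2g'=J/(1-J)$. Taking imaginary parts in the equation gives $|J|\le\beta^2\int|\lambda-w|^{-2}dH=\beta^2\im g/\im w\le1$. Hence
\[
\operatorname{Re}(1-J)\ge2\beta^2(\im w)^2\int|\lambda-w|^{-4}dH\ge2\beta^2(\im g)^2 .
\]
Thus $(\im g)^2|g'|\le1/(2\beta^4)$, and $(\im g)^3$ is Lipschitz with constant $3/(2\beta^4)$, whatever $H$ is.

Fix $z,z'$ in the upper half-plane and put $\chi(D')=\{\im g_p(z;D')\}^3-\{\im g_p(z';D')\}^3$. Passing to subsequences shows that $\limsup\sup_{D'}E\chi(D')\le C|z-z'|$, where $C$ does not depend on $K$. The function $\chi$ is $O(p^{-1/2})$-Lipschitz in $D'-\Theta$ for the Frobenius norm. By Gaussian concentration, a fixed deviation from its mean has probability at most $2e^{-cp^2}$. A grid of fixed mesh in $[-K,K]^p$ has only $e^{O(p)}$ points. Therefore
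\[
\sup_{D'}\chi(D')\le C|z-z'|+o_P(1),
\]
which covers matrices $D'$ that depend on $\Theta$. Truncating $D$ at $K$ is a change of rank at most $\tr D/K$. It alters $\chi$ by $O\{\tr D/(pK)\}$, and $E\tr D\le Cp$. Letting $K\to\infty$ gives $\chi(D)\le C|z-z'|+o_P(1)$.

Take $z=\mathrm ix$ and $z'=-x+\mathrm ix^{7/3}$. Then $\im g_p(z';D)\le x^{1/3}+x^{-7/3}F(0)$, so $\im g_p(z;D)\le Cx^{1/3}+o_P(1)$. Since $F(x)-F(0)\le2x\im g_p(z;D)$, this proves \eqref{eq:edge}.

For $0<x<\tau$, let $A^+$ equal $A^{-1}$ on the range of $I-P_x$ and zero on the range of $P_x$. Then $V-\phi(A)=P_xV+A^+\mathcal E+\{A^+-\phi(A)\}$, and so
\[
\frac1p\|V-\phi(A)\|_*\le\Big\{F(x)\frac{\|V\|_F^2}p\Big\}^{1/2}+\frac{\|\mathcal E\|_*}{px}+\frac{F(x)}\tau+\int_{(x,\tau]}\frac{dF(\lambda)}\lambda .
\]
Split the integral into finitely many dyadic intervals. By \eqref{eq:edge}, it is at most $C\tau^{1/3}+o_P(1)$. The other three terms vanish in probability as $p\to\infty$ and then $x\to0$, by \eqref{eq:pin}, \eqref{eq:edge} and Lemma~\ref{lem:dtap}. The left side is at most $1+1/\tau$, so the bound passes to expectations. \qed

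\subsection{Comparison of the scores}

\noindent\textit{Proof of Proposition~\ref{prop:score}:} Choose $\delta,k,N$ from Lemma~\ref{lem:local} with $\eps_0=\tau^{10}$. When $h=0$ and $\beta\le1$, we may instead take $\hat m\equiv0$ and $N=0$. We have $0\le a_j-\phi(1-m_j^2)\le\tau^3a_j^4$, and $x\mapsto\phi(1-x^2)$ is $2\tau^{-2}$-Lipschitz on $[-1,1]$. By Lemma~\ref{lem:tap},
\[
E\|D-\hat D(Y)\|_F\le C\tau^3\sqrt p+C\tau^{-2}E\|m-\hat m(Y)\|\le\{C\tau^3+o(1)\}\sqrt p .
\]
The Lipschitz bound for $\phi$, the inequality $\|\cdot\|_*\le\sqrt p\,\|\cdot\|_F$ and Lemma~\ref{lem:cov} now give
\begin{equation}\label{eq:Vhat}
\limsup p^{-1}E\|V-\phi\{\hat D(Y)-\Theta\}\|_*\le C\tau^{1/3}.
\end{equation}

Let $E'$ denote expectation given $(\Theta,Y_1,\dots,Y_N)$. Write $\Sigma=\Sigma(\Theta)$ and
\[
\Sigma_r=E'r(Y)r(Y)^\top,\qquad\Lambda=E'\phi\{\hat D(Y)-\Theta\},\qquad\hat\Lambda=\frac1n\sum_{i=1}^n\phi(\hat D_i-\Theta).
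\]
Then
\begin{equation}\label{eq:four}
\Delta(\Theta)=(\Lambda-\Sigma_r)+(\hat\Lambda-\Lambda)+\{(S-S_r)-(\Sigma-\Sigma_r)\}+(S_r-\hat S).
\end{equation}

For the first term, note that $E'V=E'(Y-m)(Y-m)^\top$, so $\|\Sigma_r-E'V\|_*\le4\sqrt p\,E'\|\hat m(Y)-m\|$. With \eqref{eq:Vhat}, this gives $\limsup p^{-1}E\|\Lambda-\Sigma_r\|_*\le C\tau^{1/3}$.

Under $E'$, the observations $Y_i$ with $i>N$ are independent copies of $Y$. Hence, for any matrix-valued function $f$ determined by $(\Theta,Y_1,\dots,Y_N)$,
\begin{equation}\label{eq:lln}
E'\Big\|\frac1n\sum_{i=1}^nf(Y_i)-E'f(Y)\Big\|_F^2\le\Big(\frac1n+\frac{4N^2}{n^2}\Big)\max_y\|f(y)\|_F^2 .
\end{equation}
The second term of \eqref{eq:four} thus has expected Frobenius norm $O(1)$, and expected nuclear norm $O(\sqrt p)$.

For the third term, take $f(y)=yy^\top-rr^\top=\hat my^\top+y\hat m^\top-\hat m\hat m^\top$. Its quadratic form vanishes on the orthogonal complement of $Y_1,\dots,Y_N$, for every $y$. The third term therefore has rank at most $2N$. By \eqref{eq:lln}, its expected nuclear norm is also $O(\sqrt p)$.

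For the last term, let $P$ project onto the eigenvalues of $S_r$ above $2/\tau$. Since $\Lambda\preceq I/\tau$,
\begin{align*}
\|S_r-\hat S\|_*=\tr\{P(S_r-2I/\tau)\}&\le\|\Sigma_r-\Lambda\|_*+\sqrt{\tr P}\,\|S_r-\Sigma_r\|_F-\tr P/\tau\\
&\le\|\Sigma_r-\Lambda\|_*+\tau\|S_r-\Sigma_r\|_F^2/4 .
\end{align*}
By \eqref{eq:lln}, $\limsup p^{-1}E\|S_r-\Sigma_r\|_F^2\le16/\alpha$. Adding the four bounds completes the proof. \qed

\section{Convergence to the Posterior}

We couple the algorithm with the exact Langevin diffusion, as Dalalyan and Karagulyan (2019) do for inaccurate gradients. Log-concave surrogates for a posterior are also used by Nickl and Wang (2020). Here the gradient error is controlled only at the true parameter, and only in nuclear norm.

\medskip
\noindent\textit{Proof of Theorem~\ref{th:main}:} Let $\mathcal G$ be a matrix Brownian motion with $\mathcal G_1\sim\mathrm{GOE}(\beta)$. Given $\Y$, draw $\Xi_0\sim\pi$ independently of $\mathcal G$ and the indices $I_t$, and solve
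\[
d\Xi_s=b(\Xi_s)\,ds+\sqrt2\,d\mathcal G_s .
\]
By \eqref{eq:score}, this diffusion is reversible with respect to $\pi$. Hence $(\Xi_s,\Y)$ has the law of $(\Theta,\Y)$ for every $s$, and Proposition~\ref{prop:score} applies to $\Delta(\Xi_s)$.

We have $E\|S-\Sigma(\Theta)\|_F^2\le p^2/n$ and $\|\hat S-\phi(\cdot)\|\le2/\tau$. It follows that
\begin{equation}\label{eq:moments}
E\|b(\Xi_s)\|_F^2\le Cp,\qquad E\|\Delta(\Xi_s)\|_F^2\le C_\tau p,\qquad E\|\Xi_s-\Xi_{s'}\|_F^2\le Cp|s-s'|
\end{equation}
for $|s-s'|\le1$. By the properties of $\phi$, the map $\tilde b$ is $C_\tau$-Lipschitz and
\begin{equation}\label{eq:mono}
\langle\tilde b(A)-\tilde b(A'),A-A'\rangle\le-\|A-A'\|_F^2 .
\end{equation}

Run the algorithm with $G_t=\eta^{-1/2}(\mathcal G_{t\eta}-\mathcal G_{(t-1)\eta})$, and put $\mathcal D_t=\Xi_{t\eta}-\Theta_t$. Since $\|\Theta_t\|\le3\beta$, we have $E\|\mathcal D_t\|_F^2\le Cp$. Write $s_0=(t-1)\eta$ and
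\[
H_t=\int_{s_0}^{s_0+\eta}b(\Xi_s)\,ds-\eta\,\tilde b_{I_t}(\Theta_{t-1}),\qquad\text{so that}\quad E\|H_t\|_F^2\le C_\tau\eta^2p .
\]
The map $\Pi$ is $1$-Lipschitz and $E\|\Xi_s-\Pi\Xi_s\|_F^2\to0$. Therefore
\[
E\|\mathcal D_t\|_F^2\le E\|\mathcal D_{t-1}+H_t\|_F^2+o(p).
\]
Averaging over $I_t$ and using $b=\tilde b+\rho\Delta$, we get
\begin{align*}
E\langle\mathcal D_{t-1},H_t\rangle={}&\eta E\langle\mathcal D_{t-1},\tilde b(\Xi_{s_0})-\tilde b(\Theta_{t-1})\rangle
+\int_{s_0}^{s_0+\eta}E\langle\mathcal D_{t-1},\tilde b(\Xi_s)-\tilde b(\Xi_{s_0})\rangle\,ds\\
&+\rho\int_{s_0}^{s_0+\eta}E\langle\mathcal D_{t-1},\Delta(\Xi_s)\rangle\,ds .
\end{align*}
The first term is at most $-\eta E\|\mathcal D_{t-1}\|_F^2$ by \eqref{eq:mono}. The second is at most $C_\tau\eta^{3/2}p$ by \eqref{eq:moments}. For the third, duality between the operator and nuclear norms gives
\[
\langle\mathcal D_{t-1},\Delta(\Xi_s)\rangle\le6\beta\|\Delta(\Xi_s)\|_*+\|\Xi_{s_0}-\Pi\Xi_{s_0}\|_F\|\Delta(\Xi_s)\|_F .
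\]
By Proposition~\ref{prop:score} and \eqref{eq:moments}, the third term is at most $C\eta\tau^{1/3}p+o(p)$.

Let $d_t=\limsup p^{-1}E\|\mathcal D_t\|_F^2$, so that $d_0=\beta^2$. We have shown that $d_t\le(1-2\eta)d_{t-1}+C\eta\tau^{1/3}+C_\tau\eta^{3/2}$. Iterating,
\begin{equation}\label{eq:dt}
d_t\le\beta^2e^{-2\eta t}+C\tau^{1/3}+C_\tau\eta^{1/2}.
\end{equation}
Given $\Y$, the pair $(\Theta_T,\Xi_{T\eta})$ couples the two laws in \eqref{eq:w2}, which proves that bound.

The Hessian of $-\log\pi$ is at least $p/(2\beta^2)$, because $\log Z$ is convex. By the Brascamp--Lieb inequality, the diffusion has spectral gap at least $1$. Hence $E\langle\Xi_0-\hat\Theta,\Xi_s-\hat\Theta\rangle\le e^{-s}p\mathcal R_p$, and
\[
\frac1pE\Big\|\frac1T\sum_{t=1}^T\Xi_{t\eta}-\hat\Theta\Big\|_F^2\le\frac{2\mathcal R_p}{T(1-e^{-\eta})}\le\frac C{\eta T}.
\]
Combining this with the average of \eqref{eq:dt} over $t=1,\dots,T$ proves \eqref{eq:mean}. \qed

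\medskip
\noindent\textit{Proof of Corollary~\ref{cor}:} The data carry Fisher information at most $n$ about a single coupling, and its prior information is $p/\beta^2$. The van Trees inequality gives $\liminf\mathcal R_p\ge\beta^2/(1+\alpha\beta^2)>0$. The risk of $\bar\Theta$ equals $\mathcal R_p+p^{-1}E\|\bar\Theta-\hat\Theta\|_F^2$, so (i) follows from \eqref{eq:mean}.

The law of $\mathcal D_T$ is invariant under permutations of the coordinates. Hence $pE(\mathcal D_T)_{jj'}^2\le E\|\mathcal D_T\|_F^2/(p-1)$, and (ii) follows from \eqref{eq:dt}.

For (iii), the function $A\mapsto\|A-\hat\Theta\|_F$ has variance at most $2\beta^2/p$ under $\pi$, again by Brascamp--Lieb. Its values at $\Theta$ and at $\Xi_{T\eta}$ therefore differ by $o(1)$ in $L^2$. Replace $\Xi_{T\eta}$ by $\Theta_T$ using \eqref{eq:dt}, and $\hat\Theta$ by $\bar\Theta$ using \eqref{eq:mean}. \qed

\section{The Closed Form}

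Throughout, $h=0$, $\beta\le1$ and $\hat m\equiv0$. Write $\Sigma=\Sigma(\Theta)$ and $\Omega=(1+\beta^2)I-\Theta$, so that $\hat D(y)-\Theta=\Omega$ for every $y$.

\begin{lemma}\label{lem:quad}
We have
\[
E\sup_{\|A\|\le1}E(|Y^\top AY-\tr A\Sigma|\mid\Theta)=o(p),\qquad E\|\Sigma\|=o(p),\qquad\|\Omega\Sigma-I\|_*=o_P(p).
\]
\end{lemma}

\noindent\textit{Proof of Lemma~\ref{lem:quad}:} We may take $A$ symmetric. Fix $\tau$, and choose $\delta$ as in the proof of Proposition~\ref{prop:score}. Then
\[
|Y^\top AY-\tr A\phi(\Omega)|\le|Y^\top AY-E_sY^\top AY|+\|m\|^2+\|V-\phi(\Omega)\|_* .
\]
The statistic $s^{-2}(X_s^\top AX_s-s\tr A)$ predicts $Y^\top AY$ with mean square error at most $6p/s^2$. Given $(\Theta,s)$, the first term on the right thus has expectation at most $\min(2p,\sqrt{6p}/s)$. Its average over $s$ is $o(p)$. By Lemma~\ref{lem:local} and \eqref{eq:Vhat},
\[
\limsup p^{-1}E\sup_{\|A\|\le1}E(|Y^\top AY-\tr A\phi(\Omega)|\mid\Theta)\le C\tau^{1/3}.
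\]
By duality, $p^{-1}E\|\Sigma-\phi(\Omega)\|_*$ obeys the same bound. Since $\|\phi(\Omega)\|\le1/\tau$ and $\tau$ is arbitrary, the first two claims follow. For the third, the limiting spectrum of $\Omega$ is a semicircle law on $[(1-\beta)^2,(1+\beta)^2]$. So $p^{-1}\|\Omega\phi(\Omega)-I\|_*$ is asymptotically at most the mass that this law gives to $[0,\tau]$, which vanishes with $\tau$. \qed

\medskip
\noindent\textit{Proof of Theorem~\ref{th:closed}:} Let $(\lambda_j,v_j)$ be the eigenpairs of $S$, and define
\[
\mu_p=\frac1p\sum_j\delta_{\lambda_j},\qquad\nu_p=\frac1p\sum_j(v_j^\top\Theta v_j)\delta_{\lambda_j}.
\]
We first find the limits of these measures, by the resolvent method of Bai and Zhou (2008) and Ledoit and P\'ech\'e (2011).

\smallskip
\emph{Step 1: limiting transforms.} Fix $z<0$. Let $G=(S-z)^{-1}$, let $G^{(i)}$ be the same matrix with the $i$th term of $S$ removed, and put $w=(1+n^{-1}\tr\Sigma G)^{-1}$. Since $\tr\Sigma=p$, the number $w$ lies in a fixed interval $[c,1]$ with $c>0$. Let $B$ be a function of $\Theta$ with bounded operator norm. The Sherman--Morrison formula gives
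\[
\tr B(I+zG)=\frac1n\sum_{i=1}^n\frac{Y_i^\top G^{(i)}BY_i}{1+Y_i^\top G^{(i)}Y_i/n}.
\]
By Lemma~\ref{lem:quad} we may replace the quadratic forms by their conditional means. We may then replace $G^{(i)}$ by $G$, because $\|G-G^{(i)}\|_*\le1/|z|$ and $E\|\Sigma\|=o(p)$. This yields
\begin{equation}\label{eq:res}
p^{-1}\tr B=p^{-1}\tr\{B(w\Sigma-zI)G\}+o_P(1).
\end{equation}
Taking $B=I$ gives $1+zp^{-1}\tr G=\alpha(1-w)+o_P(1)$.

Next take $B=\Theta^l(w-z\Omega)^{-1}\Omega$ for $l=0,1$. The random value of $w$ is allowed here. Indeed, with probability tending to one these matrices are bounded and Lipschitz in $w\in[c,1]$, so \eqref{eq:res} holds uniformly over that family. The last claim of Lemma~\ref{lem:quad} gives
\[
p^{-1}\tr\Theta^lG=p^{-1}\tr\{\Theta^l(w-z\Omega)^{-1}\Omega\}+o_P(1).
\]
Define $x>\beta^{-2}$ by $\kappa(x)=-w/z$. Then
\[
(w-z\Omega)^{-1}\Omega=-z^{-1}\{I-\kappa(x)(\beta^2x+1/x-\Theta)^{-1}\}.
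\]
By the semicircle law, $p^{-1}\tr\Theta^l(\beta^2x+1/x-\Theta)^{-1}=1/(\beta^2x^{l+1})+o_P(1)$ for $l=0,1$. Comparing the two expressions for $\tr G$, we obtain
\[
\frac{\kappa(x)}{\beta^2x}=\alpha\{1+z\kappa(x)\}+o_P(1).
\]
On $(\beta^{-2},\infty)$ the left side increases from $0$ to $1$, and the right side decreases from $\alpha$ to $-\infty$. So $x$ converges in probability to the unique solution, which is the root of \eqref{eq:cubic} in that interval. With $x$ now denoting this root,
\begin{equation}\label{eq:transforms}
\begin{aligned}
p^{-1}\tr G&\to g(z)=-\frac1z+\frac{\kappa(x)}{z\beta^2x}=\alpha\kappa(x)+\frac{\alpha-1}z,\\
p^{-1}\tr\Theta G&\to\vartheta(z)=\frac{\kappa(x)}{z\beta^2x^2}=\frac\alpha{zx}+\alpha^2\beta^2\{1+z\kappa(x)\}.
\end{aligned}
\end{equation}
The measures $\mu_p$ have mean $1$, and $|\nu_p|\le\|\Theta\|\mu_p$. Hence $\mu_p$ and $\nu_p$ converge weakly in probability to measures $\mu$ and $\nu$ with Stieltjes transforms $g$ and $\vartheta$, and $|\nu|\le2\beta\mu$.

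\smallskip
\emph{Step 2: $d\nu/d\mu=\xi$.} Equations \eqref{eq:cubic} and \eqref{eq:transforms} express $x$ as a rational function of $z$ and $g(z)$. They therefore extend to the upper half-plane, where $x$ solves
\begin{equation}\label{eq:poly}
(1-\alpha\beta^2zx)(1-x)(1-\beta^2x)=\alpha\beta^2x^2 .
\end{equation}
Near any $\lambda>0$ the roots of \eqref{eq:poly} stay away from $0$ and $\infty$. So $g$ is locally bounded there, and $\mu$ has a density on $(0,\infty)$. For $\mu$-almost every $\lambda>0$, the boundary value $x$ exists and is not real. The three roots are then $x$, $\bar x$ and $x_0=x_0(\lambda)$, and their product is $|x|^2x_0=1/(\alpha\beta^4\lambda)$. We also have $\im\kappa(x)=(1-\beta^2|x|^2)\im(1/x)$. By Stieltjes inversion and \eqref{eq:cubic},
\[
\frac{d\nu}{d\mu}(\lambda)=\frac{\im\vartheta}{\im g}
=\alpha\beta^2\lambda+\frac1{\lambda(1-\beta^2|x|^2)}
=\alpha\beta^2\lambda+\Big(\lambda-\frac1{\alpha\beta^2x_0}\Big)^{-1}=\xi(\lambda).
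\]

Suppose now that $\mu\{0\}=\lim_{z\uparrow0}\{-zg(z)\}$ is positive. By \eqref{eq:transforms}, $x$ then stays bounded as $z\uparrow0$. It tends to the root $x_1\ge\beta^{-2}$ of the quadratic obtained from \eqref{eq:poly} at $z=0$. Both roots satisfy $\kappa(x)=\alpha\beta^2x$, so $\mu\{0\}=1-\alpha$ and $\nu\{0\}=-\alpha/x_1$. Their product is $x_0x_1=1/\{\beta^2(1-\alpha)\}$. Hence $\nu\{0\}/\mu\{0\}=-\alpha\beta^2x_0=\xi(0)$.

\smallskip
\emph{Step 3: optimality.} Put $\mathcal R_*=\beta^2-\int\xi^2d\mu$. By Steps 1 and 2, for bounded continuous $f$,
\begin{equation}\label{eq:risk}
p^{-1}\|f(S)-\Theta\|_F^2\to\mathcal R_*+\int(f-\xi)^2d\mu
\end{equation}
in probability and in $L^1$. By the Arzel\`a--Ascoli theorem, the convergence is uniform over functions with a common bound and a common Lipschitz constant. The function $\xi=1+\beta^2-\beta^2x_0-\alpha\beta^2/\kappa(x_0)$ is bounded and continuous on $[0,\infty)$. Taking $f=\xi$ gives $\limsup\mathcal R_p\le\mathcal R_*$.

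For the converse, fix $\eps>0$ and tune the algorithm, with $\hat m\equiv0$, so that the right side of \eqref{eq:mean} is at most $\eps$. Then $E(\bar\Theta\mid\Y)=\mathcal F(S)$ for a map $\mathcal F$ on positive semidefinite matrices. By Jensen's inequality, the risk of $\mathcal F(S)$ is at most $\mathcal R_p+\eps+o(1)$.

Every $\hat D_i$ equals $(1+\beta^2)I$ and the noise is rotation invariant. Hence $\mathcal F(OSO^\top)=O\mathcal F(S)O^\top$ for orthogonal $O$. Also $\|\mathcal F\|\le3\beta$, and $\mathcal F$ is Lipschitz in Frobenius norm with a constant $L$ that does not depend on $p$, since this holds for each of the $T$ updates.

If $S$ is diagonal, invariance under sign changes shows that $\mathcal F(S)$ is diagonal, with entries $f_j$ say. Exchanging two diagonal entries of $S$ gives $|f_j-f_l|\le L|\lambda_j-\lambda_l|$. Thus $\mathcal F(S)=f(S)$ for an $L$-Lipschitz function $f$, depending on $S$, with $|f|\le3\beta$. The uniform form of \eqref{eq:risk} gives $\liminf\mathcal R_p\ge\mathcal R_*-\eps$.

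Therefore $\mathcal R_p\to\mathcal R_*$. Finally,
\[
p^{-1}E\|\xi(S)-\hat\Theta\|_F^2=p^{-1}E\|\xi(S)-\Theta\|_F^2-\mathcal R_p\to0,
\]
which completes the proof. \qed

\end{document}
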